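\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
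\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\meas}{\operatorname{meas}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Restrictions of Maass forms to hyperbolic surfaces]{Restrictions of Maass forms on $\mathrm{SL}(2,\mathbb{C})$ to hyperbolic surfaces: the exponent $1/12$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the $L^2$-norm of a normalized Hecke--Maass form $\psi$ with spectral parameter $\lambda$ on an arbitrary totally geodesic unit disc $Y$ in a compact congruence hyperbolic $3$-manifold. We prove that $\|\psi|_Y\|_{L^2(Y)}\ll\lambda^{1/12+\epsilon}$. The local exponent is $1/4$, and Hou obtained $1/4-1/1220$.

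Under a weak lower bound for the Hecke eigenvalues at small primes, which follows from any fixed zero-free half-plane for the adjoint $L$-function, we prove the optimal estimate $\|\psi|_Y\|_{L^2(Y)}\ll\lambda^\epsilon$. We also lower the unconditional bound for the Kakeya--Nikodym norm from $\lambda^{-1/20+\epsilon}$ to $\lambda^{-1/4+\epsilon}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider an $L^2$-normalized Laplace eigenfunction $\psi$ of frequency $\lambda\geq1$ on a compact Riemannian manifold. Its concentration near a hypersurface $\Sigma$ is limited by the estimate
\begin{equation}\label{eq:BGT}
\|\psi|_\Sigma\|_{L^2(\Sigma)}\ll\lambda^{1/4}
\end{equation}
of Burq, G\'erard and Tzvetkov \cite{BGT}, which is attained on round spheres. On arithmetic manifolds, the amplification method of Iwaniec and Sarnak \cite{IS} can improve such local bounds by a power of $\lambda$. Marshall \cite{Mar} used it to replace $1/4$ by $3/14+\epsilon$ for Hecke--Maass forms restricted to geodesic segments on compact arithmetic surfaces. Hou \cite{Hou} treated dimension three, and Hou and Huang \cite{HH} proved microlocal estimates of this kind on surfaces. This paper concerns dimension three.

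\subsection{Hyperbolic surface restrictions}
Let $E$ be a number field with exactly one complex place, and let $B$ be a quaternion division algebra over $E$ that is ramified at every real place. Let $\Gamma\subset B^1\subset\SL(2,\BC)$ be a congruence subgroup, and put $X=\Gamma\backslash\BH^3$. A \emph{Hecke--Maass form} is a function $\psi$ on $X$ with $\Delta\psi+(1+\lambda^2)\psi=0$ that is an eigenfunction of the spherical Hecke algebra of $B^1_\fp$ for every prime $\fp$ outside a fixed finite set. We always assume $\|\psi\|_2=1$ and $\lambda\geq1$. A \emph{geodesic unit disc} is the image in $X$ of a disc of radius one in a totally geodesic plane of $\BH^3$.

When $E$ and $B$ descend to a totally real subfield of index two, Hou \cite[Theorem 1.1]{Hou} proved that $\|\psi|_Y\|_{L^2(Y)}\ll\lambda^{1/4-1/1220+\epsilon}$ for every geodesic unit disc $Y$. To our knowledge this is the best bound so far. We save $1/6$ in the exponent of \eqref{eq:BGT}, and we do not need the subfield.

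\begin{theorem}\label{thm:main}
For every Hecke--Maass form $\psi$ on $X$, every geodesic unit disc $Y$ and every $\epsilon>0$,
\[
\|\psi|_Y\|_{L^2(Y)}\ll_{X,\epsilon}\lambda^{1/12+\epsilon}.
\]
\end{theorem}

The expected bound is $\lambda^\epsilon$. No negative exponent is possible, because the average of $\|\psi|_Y\|^2_{L^2(Y)}$ over all $Y$ is $\asymp1$. We do not prove the expected bound unconditionally. We do show that it can fail only if almost all Hecke eigenvalues at small primes are very close to zero.

The form $\psi$ determines a unitary cuspidal representation $\pi$ of $\GL(2,\BA_E)$ up to twist (Lemma \ref{lem:rep}). Let $\tau(\fp)$ be the absolute value of its normalized Hecke eigenvalue at $\fp$.

\begin{theorem}\label{thm:cond}
Fix $0<\delta,\kappa<1/2$ and put $P=\lambda^\delta$. Suppose that $\tau(\fp)\geq P^{-\kappa}$ for at least $P^{1-\kappa}$ primes with $P\leq\Nm\fp\leq2P$. Then, for every geodesic unit disc $Y$,
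\[
\|\psi|_Y\|_{L^2(Y)}\ll_{X,\delta,\kappa,\epsilon}\lambda^{\delta/2+\kappa+\epsilon}.
\]
\end{theorem}

\begin{corollary}\label{cor:opt}
Fix $\sigma_0<1$. If $L(s,\Ad\pi)\neq0$ for $\Re s>\sigma_0$, then $\|\psi|_Y\|_{L^2(Y)}\ll_{X,\sigma_0,\epsilon}\lambda^\epsilon$ for every geodesic unit disc $Y$.
\end{corollary}

Lower bounds for Hecke eigenvalues are also assumed in the conditional results of \cite{IS,Mar}, where they do not lead to the conjectured exponents.

\subsection{Kakeya--Nikodym norms}
Let $\mathcal T$ range over the $\lambda^{-1/2}$-neighborhoods of unit geodesic segments in $X$. By \cite[Theorem 1.2]{Hou}, $\|\psi\|_{L^2(\mathcal T)}\ll\lambda^{-1/20+\epsilon}$. The simpler parts of our argument give the following unconditional bound.

\begin{theorem}\label{thm:KN}
Every Hecke--Maass form on $X$ satisfies $\sup_{\mathcal T}\|\psi\|_{L^2(\mathcal T)}\ll_{X,\epsilon}\lambda^{-1/4+\epsilon}$.
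\end{theorem}

Such estimates control $L^p$-norms for $2<p<4$; see \cite{BS,LX,Qian}. For example, \cite[Theorem 1.1]{Qian} states that $\|\psi\|_{10/3}\ll\lambda^{1/5+\epsilon}\sup_{\mathcal T}\|\psi\|_{L^2(\mathcal T)}^{2/5}$. With Theorem \ref{thm:KN} it gives $\|\psi\|_{10/3}\ll\lambda^{1/10+\epsilon}$, in place of the exponent $9/50$ found there.

\subsection{Outline of the proof for Theorem \ref{thm:main}}
Put $G=\PGL(2,\BC)$ and $H=\PGL(2,\BR)$. Let $V_\theta\subset G$ be a bounded piece of the set of frames whose geodesic stays within $\theta$ of the plane of $Y$. It has volume $\ll\theta^2$. In Section \ref{sec:restriction} we construct a non-negative function $U$, a variant of the microlocal lift \cite{Zel,Lin}, such that
\[
\|\psi|_Y\|_{L^2(Y)}^2\ll1+\sum_{\substack{\lambda^{-1/2}\leq\theta\leq1\\ \theta\text{ dyadic}}}\theta^{-1}\int_{V_\theta}U^2 .
\]
From then on we use only that $U$ is bounded pointwise by its Hecke averages. This way of estimating the mass of a small set goes back to Bourgain and Lindenstrauss \cite{BL} and Silberman and Venkatesh \cite{SV}. Qualitative non-concentration on orbits of $H$ is due to Shem-Tov and Silberman \cite{SS}.

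If many $\tau(\fp)$ are not small, we amplify with primes and obtain $\int_{V_\theta}U^2\ll\theta^{1-\epsilon}$. This needs a sharp count of lattice points near a product of two cones. The underlying inequality is of the type proved by Eskin, Margulis and Mozes \cite{EMM}. We prove it by iterating Poisson summation, an idea taken from Huang's work on rational points near hypersurfaces \cite{Hua}.

If most $\tau(\fp)$ are small, we amplify with squares of primes and obtain $\theta^{2/3-\epsilon}$. As in \cite{Hou}, we distinguish whether the mass is concentrated or spread out, and use a different amplifier in each case. When the mass sits on a set of volume at most $\theta^{8/3}$, it suffices to know that the Hecke elements are well separated. Otherwise we use a high power of a short amplifier. The elements close to $H$ are then handled by a Hilbert--Schmidt estimate. The contribution of the others is a matrix coefficient of a Hecke operator, which we factor into three parts. Two parts are estimated by counting, and the third by the Ramanujan bound on average. Spectral estimates for Hecke returns also appear in the conditional part of \cite{Mar}.

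\section{Notation}

Implied constants may depend on $X$, including its finite set of exceptional primes. A set is \emph{bounded} if it lies in a compact set independent of $\psi$, $Y$ and the small parameters. We may and do assume that $\lambda$ is large, and we put $\eta=\lambda^{-1/2}$.

\subsection{Lie groups}
We represent elements of $G=\PGL(2,\BC)$ by matrices $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of determinant one. Let $K$ be the image of $\mathrm{SU}(2)$, with its probability measure, and let $a(t)=\diag(e^{t/2},e^{-t/2})$. Fix a left-invariant Riemannian distance $d$ on $G$. For $Z\subset G$, let $|Z|$ be its Haar measure, and let $N(Z,\delta)$ be the least number of $\delta$-balls covering it.

We use the model $\BH^3=\{(z,y):z\in\BC,\ y>0\}$ with origin $o=(0,1)$. The plane $\BH^2=\{\Im z=0\}$ has stabilizer $H=\PGL(2,\BR)$. The distances from $(z,y)$ to $\BH^2$ and to the vertical geodesic through $o$ have hyperbolic sines $|\Im z|/y$ and $|z|/y$. Moreover,
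\begin{equation}\label{eq:flow}
ga(t)o=(z,y)\quad\Longrightarrow\quad z/y=e^ta\bar c+e^{-t}b\bar d .
\end{equation}
For a column vector $v\in\BC^2$ put $J(v)=\Im(v_1\bar v_2)$, and define
\[
\rho(g)=|\Im(a\bar c)|+|\Im(b\bar d)|,\qquad V_\theta=\{g\in\Omega:\rho(g)\leq C\theta\}.
\]
Here the compact set $\Omega\subset G$ and the constant $C\geq1$ are arbitrary but fixed, and implied constants may depend on them. The group $H$ preserves $|J|$, so $\rho(hg)=\rho(g)$ for $h\in H$.

Let $I_\lambda$ be the space of smooth functions $v$ on nonzero row vectors in $\BC^2$ with $v(tw)=|t|^{-2-2i\lambda}v(w)$ for $t\in\BC^\times$. The action is $(gv)(w)=v(wg)$, and the invariant norm is $\|v\|^2=\frac1\pi\int_\BC|v(z,1)|^2dz$. This is the spherical principal series with Laplace eigenvalue $1+\lambda^2$. Its spherical unit vector is $v_0(w)=|w|^{-2-2i\lambda}$.

\subsection{Quaternion algebras and adelic groups}
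Let $\BA_f$ be the finite adeles of $E$. Fix a maximal order $\cO\subset B$ and an identification $B\otimes_E\BC=M_2(\BC)$. Let $K(\fq)\subset\widehat\cO^\times$ be the principal congruence subgroup of level $\fq$. We fix $\fq$ divisible by the level of $\Gamma$, by the exceptional primes and by the primes ramified in $B$, and such that
\begin{equation}\label{eq:level}
B^\times\cap K(\fq)\subset E^\times\Gamma .
\end{equation}
This is possible by Chevalley's theorem \cite{Che} that finite-index subgroups of the unit group of $E$ are congruence subgroups. Indeed, if $\Gamma$ has level $\fq_0$, it suffices that every unit $\equiv1\pmod\fq$ be the square of a unit $\equiv1\pmod{\fq_0}$. Primes $\fp\nmid\fq$ are called \emph{good}.

Let $\bG$ be the algebraic group $B^\times$ modulo its center, and let $K_f=\prod K_\fp$ be the image of $\widehat\cO^\times$ in $\bG(\BA_f)$. The space
\[
\cX=\bG(E)\backslash(G\times\bG(\BA_f))/K_f
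\]
is a finite union of compact quotients of $G$. We pull functions on $\cX$ back to $G$ by $g\mapsto(g,1)$. For $f$ compactly supported on $G$, put $f^\sharp(g,x)=\sum_{\gamma\in\bG(E)}f(\gamma g)1_{K_f}(\gamma x)$. Then $\langle u,f^\sharp\rangle=\int_Guf$ for real $u$ and $f$.

A lift of $Y$ is the translate of the unit disc about $o$ in $\BH^2$ by a bounded element $g_0\in G$. We conjugate the identification $B\otimes_E\BC=M_2(\BC)$ by $g_0$ and assume $g_0=1$. Every estimate below is uniform under such bounded conjugations.

\subsection{Hecke algebras}
For good $\fp$ and $\ell\in\{1,2\}$, let $T_{\fp,\ell}$ be the operator on $L^2(\cX)$ that \emph{averages} over the sphere of radius $\ell$ in the tree $\bG(E_\fp)/K_\fp$. These operators commute, are self-adjoint and preserve positivity.

Suppose that $\gamma\in\bG(E)$ lies in $K_\fp$ for all $\fp\mid\fq$. Put $\fn(\gamma)=\prod_{\fp\nmid\fq}\fp^{d_\fp}$, where $\gamma$ moves the base vertex at $\fp$ by the distance $d_\fp$. For $r\geq1$, let $\Gamma_\ell(r)$ be the set of such $\gamma$ for which $\fn(\gamma)$ is an $\ell$-th power and $\Nm\fn(\gamma)\leq r^4$.

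Given a nonempty set $\cP$ of good primes with norms in $[P,2P]$, we define
\begin{equation}\label{eq:amplifier}
\cA=\frac1{\#\cP}\sum_{\fp\in\cP}T_{\fp,\ell},\qquad D=\#\cP\cdot P^\ell .
\end{equation}
Let $k_j\geq0$ be the convolution kernel of $\cA^j$ on $\bG(\BA_f)$, with $K_f$ of volume one. Unfolding gives
\begin{equation}\label{eq:unfold}
\langle\cA^jf_1^\sharp,f_2^\sharp\rangle=\sum_{\gamma\in\bG(E)}k_j(\gamma)\int_Gf_1(\gamma g)f_2(g)\,dg
\end{equation}
for real $f_1,f_2$.

\begin{lemma}\label{lem:kernel}
On $\bG(E)$ we have
\begin{equation}\label{eq:kernel}
k_j\ll_j\sum_{m=0}^jD^{-(j+m)/2}\,1_{\Gamma_\ell(r_m)},\qquad r_m=(2P)^{\ell m/4}.
\end{equation}
If $\ell=j=2$, the coefficient of the term $m=1$ may be replaced by $PD^{-2}$.
\end{lemma}

\begin{proof}
In a $(q+1)$-regular tree, a walk of length $n$ between two given vertices at distance $n'$ has $(n-n')/2$ steps leading away from its endpoint. So there are at most $2^n(q+1)^{(n-n')/2}$ such walks.

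If $k_j(\gamma)\neq0$, then $\fn(\gamma)$ is the $\ell$-th power of a product of $m\leq j$ primes of $\cP$, counted with multiplicity. By the count of walks, the kernel of $T_{\fp_1,\ell}\cdots T_{\fp_j,\ell}$ at $\gamma$ is $\ll_jP^{-\ell j}P^{\ell(j-m)/2}$. It vanishes unless those $m$ primes occur among the $\fp_i$ and every $\fp_i\nmid\fn(\gamma)$ is repeated. This leaves $\ll_j(\#\cP)^{(j-m)/2}$ tuples, and \eqref{eq:kernel} follows. For $\ell=j=2$ and $m=1$, only one tuple contributes.
\end{proof}

We quote one estimate for Hecke eigenvalues, which follows from the convexity bound for Rankin--Selberg $L$-functions in Brumley \cite{Bru}. If $\sigma$ is a unitary cuspidal representation of $\GL(n,\BA_E)$ with $n\leq3$ and analytic conductor $C(\sigma)$, then
\begin{equation}\label{eq:RS}
\sum_{\Nm\fp\leq x}|\lambda_\sigma(\fp)|^2\ll_{E,\epsilon}x\,(xC(\sigma))^\epsilon,
\end{equation}
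where the sum is over unramified primes.

\subsection{Hecke--Maass forms}
The operator $T_{\fp,1}$ does not belong to the Hecke algebra of $B^1_\fp$, so we first pass to $B^\times$.

\begin{lemma}\label{lem:rep}
The lift of $\psi$ to $G$ is a sum of $O(1)$ functions $\iota(v_0)|_G$. Here $\iota$ is a $G$-equivariant map of norm $O(1)$ from $I_\lambda$ to the $K(\fq)$-fixed vectors of an infinite-dimensional unitary automorphic representation $\pi$ of $B^\times(\BA_E)$ that is trivial at the real places. The representations $\pi$ that occur are twists of each other.
\end{lemma}

\begin{proof}
By \eqref{eq:level}, $\psi$ defines a function on the identity component of $B^\times\backslash(G\times B^\times(\BA_f))/K(\fq)$. Extend it by zero and decompose it into automorphic representations $\pi$. Each has the component $I_\lambda$ at the complex place, and so has a cuspidal Jacquet--Langlands transfer, also denoted $\pi$.

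By strong approximation, the Hecke operator of $\diag(\varpi_\fp,\varpi_\fp^{-1})$ preserves each component. The extension is therefore an eigenfunction of it for all good $\fp$. Its eigenvalue on $\pi$ is
\begin{equation}\label{eq:eigen}
\Nm\fp\cdot\lambda_{\Ad\pi}(\fp)-1=\Nm\fp\,(|\lambda_\pi(\fp)|^2-1)-1 .
\end{equation}
Hence any two constituents $\pi,\pi'$ have $\Ad\pi_\fp\simeq\Ad\pi'_\fp$ for almost all $\fp$. By Ramakrishnan \cite[Theorem 4.1.2]{Ram}, this implies $\pi'\simeq\pi\otimes\chi$ for an idele class character $\chi$. This character is unramified outside $\fq$, and $\chi^2$ is a quotient of two central characters taken from a fixed finite set. There are $O(1)$ such $\chi$.
\end{proof}

By the triangle inequality we may assume that $\psi=\iota(v_0)$. With $q=\Nm\fp$, put
\[
c_{\fp,1}=\frac{\sqrt q\,\tau(\fp)}{q+1},\qquad c_{\fp,2}=\frac{|q\tau(\fp)^2-q-1|}{q(q+1)} .
\]
We call a function $u\geq0$ on $\cX$ \emph{subharmonic} if
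\begin{equation}\label{eq:subharmonic}
c_{\fp,\ell}\,u\leq T_{\fp,\ell}u\qquad\text{for all good }\fp\text{ and }\ell=1,2 .
\end{equation}
For $v\in I_\lambda$, the function $x\mapsto\max_{k\in\widehat\cO^\times}|\iota(v)(xk)|$ descends to $\cX$. It is subharmonic by the eigenvalue equations and the triangle inequality. The property \eqref{eq:subharmonic} is preserved by right translation under $G$ and by suprema. By Minkowski's inequality it is also preserved by quadratic means.

\section{\texorpdfstring{$L^2$}{L2}-norms of hyperbolic surface restrictions}\label{sec:restriction}

\subsection{Main results}
The theorems rest on three propositions. The first two are proved in this section, and the third in Section \ref{sec:amp}.

\begin{proposition}\label{prop:slab}
Let $Z$ be the set of points of $\BH^3$ within distance $4$ of $o$ and within distance $2\eta$ of $\BH^2$. Then $\|\psi|_Y\|_{L^2(Y)}^2\ll\eta^{-1}\int_Z|\psi|^2$.
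\end{proposition}

\begin{proposition}\label{prop:lift}
There is a subharmonic $U$ with $\|U\|_2\ll1$ such that, for every bounded measurable $Z\subset\BH^3$,
\[
\int_Z|\psi|^2\ll\int_GU(g)^2\,\meas\{t\in[-1,1]:\operatorname{dist}(ga(t)o,Z)\leq\eta\}\,dg .
\]
\end{proposition}

\begin{proposition}\label{prop:mass}
Let $U$ be subharmonic with $\|U\|_2\leq1$, and let $\eta\leq\theta\leq1$. Then
\[
\int_{V_\theta}U^2\ll_\epsilon\theta^{2/3-\epsilon}.
\]
Under the hypothesis of Theorem \ref{thm:cond}, we also have $\int_{V_\theta}U^2\ll_{\delta,\kappa,\epsilon}\lambda^\delta\theta^{1-4\kappa-\epsilon}$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cond}]
For $\alpha,\beta\in\BC$ we have
\begin{equation}\label{eq:time}
\meas\{t\in[-1,1]:|e^t\alpha+e^{-t}\beta|\leq4\eta\}\ll\frac{\eta}{\eta+|\alpha|+|\beta|}.
\end{equation}
Indeed, the measure is $\ll\min(1,\eta/|\alpha|)$, and the set is empty unless $|\beta|\ll|\alpha|+\eta$. Combining Propositions \ref{prop:slab} and \ref{prop:lift} with \eqref{eq:flow} and \eqref{eq:time}, we get, for a suitable $\Omega$,
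\[
\|\psi|_Y\|_{L^2(Y)}^2\ll\int_\Omega\frac{U(g)^2}{\eta+\rho(g)}\,dg\ll1+\sum_{\substack{\eta\leq\theta\leq1\\ \theta\text{ dyadic}}}\theta^{-1}\int_{V_\theta}U^2 .
\]
By Proposition \ref{prop:mass} this is $\ll\lambda^{1/6+\epsilon}$ in general, and $\ll\lambda^{\delta+2\kappa+\epsilon}$ under the hypothesis of Theorem \ref{thm:cond}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:opt}]
Fix small $\delta,\kappa$, put $P=\lambda^\delta$, and let $w\geq0$ be a nonzero smooth function supported in $[1,2]$. The explicit formula gives
\[
\sum_\fp(\tau(\fp)^2-1)\,w(\Nm\fp/P)\log\Nm\fp\ll P^{\sigma_1}\log\lambda
\]
for some $\sigma_1<1$ depending on $\sigma_0$. Here the higher prime powers are removed using the exponent $7/64$ towards the Ramanujan conjecture \cite{BB}. By the prime ideal theorem, the sum of $\tau(\fp)^2$ over the primes with $P\leq\Nm\fp\leq2P$ and $\tau(\fp)\geq1/2$ is $\gg P/\log P$.

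We also have $\sum_{\Nm\fp\leq2P}\tau(\fp)^4\ll P\lambda^\epsilon$. This is trivial if $\pi$ is dihedral, and otherwise follows from \eqref{eq:RS} for the cuspidal representation $\Ad\pi$ of \cite{GJ}. By Cauchy--Schwarz, $\gg P\lambda^{-\epsilon}$ primes in the range have $\tau(\fp)\geq1/2$. So Theorem \ref{thm:cond} applies for large $\lambda$, with $\delta$ and $\kappa$ as small as we please.
\end{proof}

\subsection{Proof of Proposition \ref{prop:slab}}
We use Fermi coordinates $(x,s)\in\BH^2\times\BR$, in which the metric is $ds^2+\cosh^2s\,g_{\BH^2}$. Let $\Delta_0$ be the Laplacian of $\BH^2$. The function $f=\psi\cosh s$ satisfies
\[
\partial_s^2f+(\cosh s)^{-2}\Delta_0f+\lambda^2f=0 .
\]
Let $\chi_1(x)$ be a smooth cutoff equal to $1$ on the unit disc and supported in the disc of radius $2$. Let $\chi_2(s)$ be a smooth bump adapted to $[-\eta,\eta]$ with $\chi_2(0)=1$. Put $w=\chi_1\chi_2f$ and $\cN=\|\psi\|_{L^2(Z)}$.

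By interior elliptic estimates on balls of radius $\lambda^{-1}$, the derivatives of $f$ of order $j\leq2$ have $L^2$-norm $\ll\lambda^j\cN$ on the support of $\chi_1\chi_2$. Therefore
\begin{align*}
(\partial_s^2+\Delta_0+\lambda^2)w&=\chi_1\chi_2\tanh^2s\,\Delta_0f+\chi_2[\Delta_0,\chi_1]f-\chi_1\chi_2''f+2\partial_s(\chi_1\chi_2'f)\\
&=\lambda F_0+\lambda^{1/2}\partial_sF_1,
\end{align*}
where $F_0$, $F_1$ and $w$ have norm $\ll\cN$ in $L^2(\BH^2\times\BR)$. Take the spectral transform of $-\Delta_0$, with variable $\mu$, and the Fourier transform in $s$, with variable $\lambda^{1/2}\zeta$. With $c=(\lambda^2-\mu)/\lambda$, we obtain
\[
|\widehat w|\leq m_c(\zeta)\big(|\widehat F_0|+|\widehat F_1|+|\widehat w|\big),\qquad m_c(\zeta)=\frac{1+|\zeta|}{1+|\zeta|+|\zeta^2-c|}.
\]
Let $b=\max(c,0)^{1/2}$. Since $|\zeta^2-c|\geq|\zeta|\,\big||\zeta|-b\big|$, we have $m_c(\zeta)\ll(1+||\zeta|-b|)^{-1}$ for $|\zeta|\geq1$. Also $m_c\leq1$, so $\int m_c^2\,d\zeta\ll1$ uniformly in $c$. Fourier inversion at $s=0$, Cauchy--Schwarz and Plancherel now give $\|w(\cdot,0)\|_2^2\ll\lambda^{1/2}\cN^2$. \qed

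\subsection{Proof of Proposition \ref{prop:lift}}
For $\phi\in C_c^\infty(\BC)$, define $v_\phi\in I_\lambda$ by $v_\phi(z,1)=\eta^{-1}\phi(z/\eta)$. For fixed $R\geq1$ put
\[
U_R(x)=\sup\big\{|\iota(v_\phi)(xk)|:\ k\in\widehat\cO^\times,\ \operatorname{supp}\phi\subset\{|\zeta|\leq R\},\ \|\phi\|_{C^2}\leq1\big\}.
\]
This function is subharmonic. To bound its norm, expand $\phi$ in the characters $e_n$, $n\in\BZ^2$, of the square $[-2R,2R]^2$. This gives $\phi=\sum c_n\chi e_n$ with a fixed cutoff $\chi$ and $\sum(1+|n|)^4|c_n|^2\ll1$. Hence
\[
U_R(x)^2\ll\sum_{k\in\widehat\cO^\times/K(\fq)}\ \sum_n(1+|n|)^{-4}|\iota(v_{\chi e_n})(xk)|^2,
\]
and $\|U_R\|_2\ll_R1$ because $\|v_{\chi e_n}\|\ll_R1$.

Suppose that $g=\left(\begin{smallmatrix}a&\eta b\\\eta c&d\end{smallmatrix}\right)$ has determinant one and that $a,b,c,d$ are bounded. Direct substitution gives
\begin{equation}\label{eq:coherent}
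gv_\phi=|d|^{-2i\lambda}v_{\phi_g},\qquad\phi_g(\zeta)=|d|^{-2}\Big|1+\frac{\eta^2b\zeta}{d}\Big|^{-2-2i\lambda}\phi\Big(\frac{a\zeta+c}{d+\eta^2b\zeta}\Big).
\end{equation}
For fixed $\phi$, the function $\phi_g$ has bounded support. Since $\lambda\eta^2=1$, its derivatives in $\zeta,a,b,c,d$ are bounded independently of $\lambda$. Taking $g=a(-t)$ in \eqref{eq:coherent}, we find
\begin{equation}\label{eq:invariance}
U_R(x)\ll U_{3R}(xa(t))\qquad(|t|\leq1).
\end{equation}

We claim that, for a sufficiently large fixed $R$ and all $g\in G$,
\begin{equation}\label{eq:ball}
\eta^{-3}\int_{\operatorname{dist}(x,go)\leq\eta}|\psi(x)|^2dx\ll\int_KU_R(gk)^2dk .
\end{equation}
Fix a nonzero $\phi\geq0$ supported in the unit disc. Then
\[
\langle v_\phi,v_0\rangle=\frac\eta\pi\int\phi(\zeta)(1+\eta^2|\zeta|^2)^{-1+i\lambda}d\zeta
\]
has absolute value $\asymp\eta$, as the argument of the integrand lies in $[0,1]$. So $v_0=c_0\int_Kkv_\phi\,dk$ with $|c_0|\asymp\eta^{-1}$.

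Let $W$ range over a bounded set of traceless Hermitian matrices. The lower right entry $d$ of $\exp(\eta k^{-1}Wk)$ satisfies $\log d=\eta(k^{-1}Wk)_{22}+O(\eta^2)$, with the same bound for all $W$-derivatives of the error. Write $-2(k^{-1}Wk)_{22}=\langle W,\xi_k\rangle$. Then $\xi_k$ is uniformly distributed on a fixed sphere in $\BR^3$. By \eqref{eq:coherent},
\[
\psi(g\exp(\eta W))=c_0\int_K\iota\big(\exp(\eta k^{-1}Wk)v_\phi\big)(gk)\,dk=c_0\int_Ke^{i\langle W,\xi_k\rangle/\eta}\,b_k(W)\,dk,
\]
where $|\partial_W^\alpha b_k|\ll_\alpha U_R(gk)$. We square, integrate against a fixed smooth cutoff in $W$, and integrate by parts three times. This bounds the left side of \eqref{eq:ball} by
\[
\ll\eta^{-2}\int_K\int_K(1+|\xi_k-\xi_{k'}|/\eta)^{-3}\,U_R(gk)U_R(gk')\,dk\,dk' .
\]
The kernel has integral $\ll\eta^2$ in each variable, so Schur's test proves \eqref{eq:ball}.

Now integrate \eqref{eq:ball} over the $g$ with $\operatorname{dist}(go,Z)\leq\eta$, and average \eqref{eq:invariance} over $t$. The proposition follows with $U=U_{3R}$. \qed

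\section{Geodesics near \texorpdfstring{$\BH^2$}{H2}}\label{sec:geometry}

From now on $\theta$ is small, since Proposition \ref{prop:mass} is trivial otherwise. For $x\in G$, let $\partial x\in\BP^1(\BC)^2$ be the pair of lines spanned by the columns of $x$. These are the endpoints of the geodesic $xa(t)o$. The map $\partial$ is a $G$-equivariant submersion.

For a unit vector $v$, the distance from $[v]$ to $\BP^1(\BR)$ is $\asymp|J(v)|$. So for $x\in V_\theta$ we may choose real unit vectors $w_x,w_x'$ with $|\det(w_x,w_x')|\gg1$ such that $\partial x$ is within $O(\theta)$ of $([w_x],[w_x'])$. It follows that $|V_\theta|\ll\theta^2$. The same bound at a larger scale gives
\begin{equation}\label{eq:cover}
N(V_\theta,\delta)\ll\delta^{-4}\qquad(\theta\leq\delta\leq1).
\end{equation}

To $g\in G$ we attach the real binary quadratic form $q_g(w)=J(gw)$, $w\in\BR^2$. For bounded $g$,
\begin{equation}\label{eq:roots}
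x\in V_\theta,\quad\rho(gx)\ll\theta\quad\Longrightarrow\quad|q_g(w_x)|+|q_g(w_x')|\ll\theta .
\end{equation}
Near $H$ we use the coordinates $g=h\exp(i\xi)$, with $h\in H$ and small $\xi\in\mathfrak{sl}(2,\BR)$. They are bi-Lipschitz on bounded sets, and $|\xi|\asymp d(g,H)$. We have $\exp(i\xi)=\alpha+i\beta\xi$ with real scalars $\alpha,\beta$ close to $1$, so
\begin{equation}\label{eq:q}
q_g(w)=\pm\alpha\beta\det(\xi w,w).
\end{equation}
The map $\xi\mapsto\det(\xi w,w)$ is a linear isomorphism onto the space of binary quadratic forms, and $q_g=0$ only for $g\in H$. Hence $\|q_g\|\asymp d(g,H)$ for all bounded $g$.

\begin{lemma}\label{lem:geometry}
Let $\theta\leq\omega\leq1$.
\begin{enumerate}
\item If $g$ is bounded and $d(g,H)\gg\omega$, then the image under $\partial$ of $\{x\in V_\theta:\rho(gx)\ll\theta\}$ is covered by $O(1)$ balls of radius $\theta/\omega$. The set itself has measure $\ll\theta^4\omega^{-2}$.
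\item For $x\in V_\theta$, the bounded $g$ with $d(g,H)\ll\omega$ and $\rho(gx)\ll\theta$ form a set of measure $\ll\omega\theta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\omega/\theta$ is large and that the set contains some $x$. Write $q_g(sw_x+tw_x')=c_1s^2+c_2st+c_3t^2$. By \eqref{eq:roots} we have $c_1,c_3\ll\theta$, so $|c_2|\gg\omega$. A unit vector at which $q_g\ll\theta$ thus has $st\ll\theta/\omega$, and lies within $O(\theta/\omega)$ of $\pm w_x$ or $\pm w'_x$. By \eqref{eq:roots} this applies to both endpoints of any element of the set. Each endpoint is also within $O(\theta)$ of $\BP^1(\BR)$, so it lies in a region of area $\ll\theta^2/\omega$.

(2) If $\omega\gg1$, this follows from $|V_\theta|\ll\theta^2$. Otherwise write $g=h\exp(i\xi)$. Evaluation at $w_x$ and evaluation at $w'_x$ are uniformly independent functionals on binary quadratic forms. So \eqref{eq:roots} and \eqref{eq:q} confine $\xi$ to a box with sides $O(\omega)$, $O(\theta)$ and $O(\theta)$.
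\end{proof}

\section{Estimates of Hecke returns}

\subsection{Estimates for arbitrary norms}
We use two standard facts about a lattice $\cL\subset\BR^n$ and a symmetric convex body $\cC$ with polar $\cC^\circ$. First, a translate of $t\cC$ contains $\ll_n(1+t)^n\#(\cL\cap\cC)$ lattice points. Second,
\begin{equation}\label{eq:transference}
\#(\cL\cap\cC)\asymp_n\frac{\operatorname{vol}\cC}{\operatorname{covol}\cL}\,\#(\cL^*\cap\cC^\circ).
\end{equation}
The first follows by covering with translates of $\frac12\cC$. For the second, John's theorem reduces us to the unit ball. The count is then comparable to $\sum_{v\in\cL}e^{-\pi|v|^2}$, and Poisson summation applies.

Let $\BB$ be the unit ball of $\BC^2$. For a real unit vector $w$ and $0<s\leq1\leq r$, put
\[
\cR_w(r,s)=\{v\in\BC^2:|v|\leq r,\ |\det(v,w)|\leq s\}.
\]

\begin{lemma}\label{lem:lattice}
For every lattice $\cL\subset\BC^2\times\BR^m$ and every symmetric convex body $\cK\subset\BR^m$,
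\[
\int_{S^1}\#\big(\cL\cap(\cR_w(r,1/r)\times\cK)\big)\,dw\ll_{m,\epsilon}r^\epsilon\,\#\big(\cL\cap(\BB\times\cK)\big).
\]
\end{lemma}

\begin{proof}
Define
\[
\Phi(r,s)=\sup_{\cL,\cK}\frac{\int_{S^1}\#(\cL\cap(\cR_w(r,s)\times\cK))\,dw}{\#(\cL\cap(\BB\times\cK))}.
\]
Covering $\cR_w(r,s)$ by translates of $\BB$ gives $\Phi(r,s)\ll r^2$.

The body $\cR_w(r,s)$ has volume $\asymp(rs)^2$. Up to bounded dilations, the polar of $\cR_w(r,s)\times\cK$ is $\cR_{w^\perp}(1/s,1/r)\times\cK^\circ$. Applying \eqref{eq:transference} to the numerator and the denominator, we get
\begin{equation}\label{eq:dual}
\Phi(r,s)\ll(rs)^2\,\Phi(1/s,1/r).
\end{equation}

Let $s\leq s'\leq1$ and $|v|>1$. The set of $w$ with $|\det(v,w)|\leq s$ has measure $\ll s/|v|$. If it is nonempty, the set where $|\det(v,w)|\leq2s'$ has measure $\gg s'/|v|$. The points with $|v|\leq1$ contribute $O(1)$ to $\Phi$, so
\begin{equation}\label{eq:monotone}
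\Phi(r,s)\ll1+\frac s{s'}\,\Phi(r,s').
\end{equation}

For $1\leq r'\leq r$, we apply \eqref{eq:monotone}, \eqref{eq:dual} and \eqref{eq:monotone} in turn:
\[
\Phi(r,1/r)\ll1+\frac{r'}r\Phi(r,1/r')\ll1+\frac r{r'}\Phi(r',1/r)\ll\frac r{r'}+\Phi(r',1/r').
\]
The resulting constant $C_0\geq2$ depends only on $m$. Iterating with a fixed ratio $r/r'=t$ gives $\Phi(r,1/r)\ll_tr^{\log C_0/\log t}$, and $t$ may be taken arbitrarily large.
\end{proof}

\begin{proposition}\label{prop:count1}
If $x\in G$ is bounded and $\theta\ll r^{-2}$, then $\#\{\gamma\in\Gamma_1(r):\gamma x\in V_\theta\}\ll_\epsilon r^{4+\epsilon}$.
\end{proposition}

\begin{proof}
By a dyadic decomposition we may assume $\Nm\fn(\gamma)\asymp r^4$. Since the class group is finite, $\gamma$ has a representative $\beta\in\cO$ with $\Nm(\nrd\beta)\asymp r^4$. By the unit theorem we may arrange that $\nrd\beta\asymp1$ at every real place. Then $\beta$ is bounded at the real places, where $B$ is definite, and $|\det\beta|\asymp r^2$ at the complex place.

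As $\gamma x\in V_\theta$, the columns $v_1,v_2$ of $\beta x$ have length $\asymp r$, and $\det(v_i,w_i)\ll r\theta\ll1/r$ for some real unit vectors $w_i$. This remains true when each $w_i$ moves in an arc of length $r^{-2}$.

Let $\cL\subset\BC^2\times\BC^2\times\BR^m$ be the lattice obtained from $\cO\subset B\otimes_{\mathbb Q}\BR$ by multiplying the complex component on the right by $x$. It lies in a fixed compact family of lattices. With $\cK$ the unit ball of $\BR^m$, the number of $\gamma$ is
\[
\ll r^4\int_{S^1}\int_{S^1}\#\big(\cL\cap(\cR_{w_1}(r,1/r)\times\cR_{w_2}(r,1/r)\times\cK)\big)\,dw_1\,dw_2 .
\]
Applying Lemma \ref{lem:lattice} to each variable bounds this by $\ll r^{4+\epsilon}\#(\cL\cap(\BB\times\BB\times\cK))\ll r^{4+\epsilon}$.
\end{proof}

\subsection{Estimates for square norms}

\begin{lemma}\label{lem:separation}
For every bounded $Z\subset G$ we have $\#(\Gamma_2(r)\cap Z)\ll N(Z,1/r)$. In particular, the number of bounded $\gamma\in\Gamma_2(r)$ with $d(\gamma,H)\ll\omega$ is $\ll r^3+r^6\omega^3$.
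\end{lemma}

\begin{proof}
For $\gamma\in\Gamma_2(r)$, the class of $\nrd\gamma$ in $E^\times/E^{\times2}$ has even valuation at every finite place. Only finitely many classes have this property. So it suffices to show that distinct bounded $\gamma_1,\gamma_2\in\Gamma_2(r)$ in the same class satisfy $d(\gamma_1,\gamma_2)\gg1/r$.

Write $\fn(\gamma_i)=\fl_i^2$, so that $\Nm\fl_i\leq r^2$. Represent $\gamma_1^{-1}\gamma_2$ by $\beta\in B^1$, with the sign chosen so that $\|\beta-1\|\ll d(\gamma_1,\gamma_2)$ at the complex place. The triangle inequality in the trees gives $\beta\in(\fl_1\fl_2)^{-1}\cO$. Since $B$ is a division algebra,
\[
y=\nrd(\beta-1)=2-\trd\beta
\]
is a nonzero element of $(\fl_1\fl_2)^{-1}$. Its absolute value is at most $4$ at each real place, and is $\ll d(\gamma_1,\gamma_2)^2$ at the complex place. Therefore $r^{-4}\leq|\Nm_{E/\mathbb Q}\,y|\ll d(\gamma_1,\gamma_2)^4$.
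\end{proof}

\begin{proposition}\label{prop:near}
Let $Q=\theta^{-1/3}$ and $1\leq r\ll Q^2$. For every measurable $S\subset V_\theta$,
\[
\sum_{\substack{\gamma\in\Gamma_2(r)\\d(\gamma,H)\leq1/Q}}|S\cap\gamma^{-1}S|\ll r^3|S| .
\]
\end{proposition}

\begin{proof}
Only bounded $\gamma$ contribute. By Lemma \ref{lem:separation}, those with $d(\gamma,H)\leq1/r$ contribute $\ll r^3|S|$. We divide the others into dyadic ranges $\omega/2<d(\gamma,H)\leq\omega$, with $1/r\leq\omega\leq1/Q$. Note that $\theta\leq1/r$.

Fix a range and put $\delta=\theta/\omega$. Partition $\BP^1(\BC)^2$ into cells of diameter $\ll\delta$, so that each $\delta$-ball meets $O(1)$ cells. Pulling back by $\partial$ gives a partition $S=\bigsqcup S_i$. Let $A_{ij}$ be the number of $\gamma$ in the range with $S_i\cap\gamma^{-1}S_j\neq\varnothing$. The range contributes at most
\begin{equation}\label{eq:HS}
\sum_{i,j}A_{ij}|S_i|^{1/2}|S_j|^{1/2}\leq\Big(\max_{i,j}A_{ij}\cdot\sum_{i,j}A_{ij}\Big)^{1/2}|S| .
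\end{equation}
By Lemma \ref{lem:geometry}(1), each $\gamma$ is counted for $O(1)$ indices $i$. As $\gamma$ is Lipschitz on $\BP^1(\BC)^2$, it is counted for $O(1)$ pairs $(i,j)$. So Lemma \ref{lem:separation} gives $\sum A_{ij}\ll r^6\omega^3$.

To bound a single $A_{ij}$, fix $x_0\in S_i$ and $y_0\in S_j$, and put $w=w_{x_0}$, $w'=w'_{x_0}$. Suppose that $\gamma=h\exp(i\xi)$ maps some $x\in S_i$ into $S_j$. Since $w=\pm w_x+O(\delta)$ and $\|q_\gamma\|\ll\omega$, \eqref{eq:roots} gives $q_\gamma(w)\ll\theta+\omega\delta\ll\theta$. The same holds for $w'$. By \eqref{eq:q}, $\xi$ lies in a fixed box with sides $O(\omega)$, $O(\theta)$ and $O(\theta)$. This box is covered by $O(r\omega)$ balls of radius $1/r$.

Next, $\exp(i\xi)$ moves $[w]$ by $\ll|\det(\xi w,w)|\ll\theta\leq\delta$, and likewise $[w']$. So $h$ maps $([w],[w'])$ to within $O(\delta)$ of $([w_{y_0}],[w'_{y_0}])$. The group $H$ acts transitively on pairs of distinct points of $\BP^1(\BR)$, with one-dimensional stabilizers. Hence $h$ lies within $O(\delta)$ of a bounded piece of a fixed coset of such a stabilizer. This set is covered by $O(r(1+r\delta)^2)$ balls of radius $1/r$. Lemma \ref{lem:separation} now gives
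\[
A_{ij}\ll r^2\omega(1+r\delta)^2 .
\]

Thus \eqref{eq:HS} is
\[
\ll r^3(r\omega^2+r^2\omega\theta)|S|\ll r^3\big((Q\omega)^2+Q\omega\big)|S|,
\]
and we sum over dyadic $\omega\leq1/Q$.
\end{proof}

\section{Bounds near the surface}\label{sec:amp}

In this section we prove Proposition \ref{prop:mass}. Throughout, $u$ is a subharmonic function with $\|u\|_2\leq1$. We write $A\lessapprox A'$ if $A\ll_\epsilon\theta^{-\epsilon}A'$ for every $\epsilon>0$. Constants may depend on the powers of $\cA$ that occur.

\subsection{Amplification inequalities}
Suppose that $c_{\fp,\ell}\geq c>0$ for all $\fp\in\cP$. By \eqref{eq:subharmonic} we have $u\leq c^{-j}\cA^ju$. For a bounded measurable set $S$, it follows that $\int_Su\leq c^{-j}\|\cA^j1_S^\sharp\|_2$. By \eqref{eq:unfold},
\begin{equation}\label{eq:amp}
\Big(\int_Su\Big)^2\leq c^{-2j}\sum_\gamma k_{2j}(\gamma)\,|S\cap\gamma^{-1}S|\leq c^{-2j}|S|\,\sup_{x\in S}\sum_{\gamma x\in S}k_{2j}(\gamma).
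\end{equation}
The next lemma converts such estimates into $L^2$-bounds.

\begin{lemma}\label{lem:weak}
Let $Z\subset G$ be bounded and measurable. Suppose that $(\int_Su)^2\leq\Lambda|S|$ for every $u$ as above and every disjoint union $S$ of $\theta$-balls centered in $Z$. Then $\int_ZU^2\ll\Lambda\log(1/\theta)$ for every subharmonic $U$ with $\|U\|_2\leq1$.
\end{lemma}

\begin{proof}
Choose a maximal $2\theta$-separated set $g_1,g_2,\dots$ in $Z$. It has $O(\theta^{-6})$ elements. Let $m_n$ be the integral of $U^2$ over the $2\theta$-ball about $g_n$, and order the points so that $m_1\geq m_2\geq\cdots$.

Let $u(x)^2$ be the mean of $U(xg)^2$ over $d(g,1)\leq3\theta$. Then $u$ is subharmonic, $\|u\|_2\leq1$, and $u^2\gg\theta^{-6}m_n$ on the $\theta$-ball about $g_n$. Taking for $S$ the union of the first $n$ such balls gives $nm_n\ll\Lambda$. Now sum over $n$.
\end{proof}

If $Z\subset V_\theta$, the sets $S$ in this lemma lie in $V_\theta$ after we enlarge $\Omega$ and $C$.

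\subsection{Amplification by primes}

\begin{proposition}\label{prop:primes}
Suppose that $\tau(\fp)\gg P^{-\kappa}$ for $\gg P^{1-\kappa}$ good primes with norms in $[P,2P]$, and that $P^j\leq1/\theta$. Then $(\int_Su)^2\lessapprox P^{-j(1-4\kappa)}|S|$ for every measurable $S\subset V_\theta$.
\end{proposition}

\begin{proof}
Use these primes in \eqref{eq:amplifier} with $\ell=1$. Then $c\gg P^{-1/2-\kappa}$ and $D\gg P^{2-\kappa}$. For $m\leq2j$ we have $r_m^2\ll P^j\leq1/\theta$. So Lemma \ref{lem:kernel} and Proposition \ref{prop:count1} give
\[
\sum_{\gamma x\in S}k_{2j}(\gamma)\lessapprox\sum_{m\leq2j}D^{-j-m/2}P^m\ll P^{-2j+2\kappa j}.
\]
Insert this in \eqref{eq:amp}.
\end{proof}

\subsection{Amplification by squares of primes}
We call a large number $P$ \emph{degenerate} if at least half of the good primes with norms in $[P,2P]$ have $\tau(\fp)\leq1/2$. For degenerate $P$ we use these primes in \eqref{eq:amplifier} with $\ell=2$. Then
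\[
c\gg P^{-1},\qquad D\gg P^3/\log P,\qquad r_m=(2P)^{m/2}.
\]
Our first estimate is for sets of small volume.

\begin{proposition}\label{prop:small}
Suppose that $P=1/\theta$ is degenerate, and that $S\subset V_\theta$ is a disjoint union of $\theta$-balls. Then
\[
\Big(\int_Su\Big)^2\lessapprox(\theta+\theta^{-2}|S|)\,|S| .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:kernel}, $k_2\lessapprox\theta^31_{\Gamma_2(1)}+\theta^51_{\Gamma_2(r_1)}+\theta^61_{\Gamma_2(r_2)}$. By Lemma \ref{lem:separation} and \eqref{eq:cover}, these three sets have $O(1)$, $O(\theta^{-2})$ and $O(\theta^{-6}|S|)$ elements in $Sx^{-1}$. Hence $\sum_{\gamma x\in S}k_2(\gamma)\lessapprox\theta^3+|S|$. Apply \eqref{eq:amp} with $j=1$.
\end{proof}

For larger sets we fix an integer $\nu\geq1$ and put
\[
Q=\theta^{-1/3},\qquad P=Q^{1/\nu}.
\]

\begin{proposition}\label{prop:large}
Suppose that $P=Q^{1/\nu}$ is degenerate, and that $S\subset V_\theta$ has $|S|\geq\theta^{8/3}$. Then
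\[
\Big(\int_Su\Big)^2\lessapprox P\,\theta^{2/3}|S| .
\]
\end{proposition}

We first prove two estimates for the operator $\cA$ attached to this $P$.

\begin{lemma}\label{lem:nearH}
Let $j\leq3\nu$, and let $f\geq0$ be supported in a bounded set within $O(P^{-j})$ of $H$. Then $\|\cA^jf^\sharp\|_2\lessapprox P^{-3j/2}\|f\|_2$.
\end{lemma}

\begin{proof}
Expand $\langle\cA^{2j}f^\sharp,f^\sharp\rangle$ by \eqref{eq:unfold}. Each integral is at most $\|f\|_2^2$, and it vanishes unless $\gamma$ is bounded and $d(\gamma,H)\ll P^{-j}$. For $m\leq2j$ we have $r_m\ll P^j$, so by Lemma \ref{lem:separation} the set $\Gamma_2(r_m)$ contains $\ll P^{3m/2}$ such $\gamma$. Their coefficient in \eqref{eq:kernel} is $\lessapprox P^{-3j-3m/2}$.
\end{proof}

Fix nonzero smooth bumps $\chi_1\geq0$ on $H$ and $\chi_2\geq0$ on $\mathfrak{sl}(2,\BR)$. Define a function on $G$, supported near $H$, by $\chi(h\exp(i\xi))=\chi_1(h)\chi_2(\xi/\theta)$. Then $\|\chi\|_1\asymp\|\chi\|_2^2\asymp\theta^3$.

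\begin{lemma}\label{lem:mixing}
Let $\omega=P^{-n}$ with $0\leq n\leq\nu$, and let $W\geq0$ be supported in a bounded set within $O(\omega)$ of $H$. Then
\[
\theta^{-3}\langle\cA^{4\nu}\chi^\sharp,W^\sharp\rangle\lessapprox\|W\|_1+Q^{-1}\omega^{1/2}\|W\|_2 .
\]
\end{lemma}

\begin{proof}
Write $\chi^\sharp=f_0+f_1+f_2$ according to the spectral decomposition of $L^2(\cX)$. Here $f_0$ is the part in the one-dimensional representations, $f_1$ is the part in the representations whose cuspidal transfer $\sigma$ has $C(\sigma)\leq\theta^{-8}$, and $f_2$ is the rest.

The function $f_0$ is locally constant and $\ll\|\chi\|_1$. As $\cA$ is an averaging operator, $f_0$ contributes $\ll\theta^3\|W\|_1$ to the inner product.

The representations $\sigma$ have bounded conductor away from the complex place. So the eigenvalue $z_\sigma$ of the holomorphic Casimir operator of $G$ satisfies $C(\sigma)\ll(1+|z_\sigma|)^2$, and $|z_\sigma|\gg\theta^{-4}$ on the spectrum of $f_2$. The $N$-th power of the Casimir operator maps $\chi^\sharp$ to a function of norm $\ll_N\theta^{-2N}$. Hence $\|f_2\|_2\ll_N\theta^{2N}$, and $f_2$ contributes $\ll\theta^{10}\|W\|_2$.

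By \eqref{eq:eigen} and \eqref{eq:RS}, the eigenvalues of $\cA$ on the spectrum of $f_1$ are
\[
\ll\frac1{P\,\#\cP}\sum_{\fp\in\cP}(1+|\lambda_\sigma(\fp)|^2)\lessapprox P^{-1}.
\]
We factor $\cA^{4\nu}=\cA^n\cA^{\nu-n}\cA^{3\nu}$. Using this bound for the middle factor and Lemma \ref{lem:nearH} for the other two, we get
\[
|\langle\cA^{4\nu}f_1,W^\sharp\rangle|\lessapprox(Q\omega)^{-1}\|\cA^{3\nu}\chi^\sharp\|_2\,\|\cA^nW^\sharp\|_2\lessapprox(Q\omega)^{-1}\cdot\theta^3\cdot\omega^{3/2}\|W\|_2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
We apply \eqref{eq:amp} with $j=2\nu$. Since $c^{-4\nu}\ll Q^4=\theta^{-4/3}$, it suffices to show that
\begin{equation}\label{eq:goal}
\sum_\gamma k_{4\nu}(\gamma)\,|S\cap\gamma^{-1}S|\lessapprox P\theta^2|S| .
\end{equation}
By \eqref{eq:kernel} we have $k_{4\nu}\lessapprox\theta^2\sum_{m\leq4\nu}r_m^{-3}1_{\Gamma_2(r_m)}$, where $r_m\ll Q^2$. So by Proposition \ref{prop:near}, the $\gamma$ with $d(\gamma,H)\leq1/Q$ contribute $\lessapprox\theta^2|S|$.

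The other contributing $\gamma$ are bounded. They fall into the ranges $\omega/P<d(\gamma,H)\ll\omega$, where $\omega=P^{-n}$ and $0\leq n<\nu$. Let $\Sigma_\omega$ be the contribution of one range. For a large constant $C'$, define
\[
F(g)=|\{x\in S:\rho(gx)\leq C'\theta\}|\qquad\text{if }d(g,1)\leq C'\text{ and }\frac\omega{2P}\leq d(g,H)\leq C'\omega,
\]
and $F(g)=0$ otherwise. Lemma \ref{lem:geometry}(1) gives $\|F\|_\infty\ll P^2\theta^4\omega^{-2}$. Together with Lemma \ref{lem:geometry}(2) and Fubini's theorem, this yields
\begin{equation}\label{eq:F}
\|F\|_1\ll\omega\theta^2|S|,\qquad\|F\|_2\ll P\theta^3\omega^{-1/2}|S|^{1/2}.
\end{equation}

Let $\gamma$ be in the range, and let $y=h\exp(i\xi)$ be in the support of $\chi$. Then $y^{-1}\gamma$ is within $O(\theta)$ of $h^{-1}\gamma$. Both $\rho$ and $d(\cdot,H)$ are left $H$-invariant, and $\omega/P\geq\theta^{1/3}$. So $|S\cap\gamma^{-1}S|\leq F(y^{-1}\gamma)$ if $C'$ is large enough. We average this against $\chi(y)$, substitute $y=\gamma g$, and put $W(g)=F(g^{-1})$. By \eqref{eq:unfold} and positivity,
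\[
\Sigma_\omega\ll\theta^{-3}\sum_\gamma k_{4\nu}(\gamma)\int_G\chi(\gamma g)W(g)\,dg=\theta^{-3}\langle\cA^{4\nu}\chi^\sharp,W^\sharp\rangle .
\]
Lemma \ref{lem:mixing} and \eqref{eq:F} now give
\[
\Sigma_\omega\lessapprox\theta^2|S|+P\theta^{10/3}|S|^{1/2}.
\]
Since $\theta^{4/3}\leq|S|^{1/2}$, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mass}}
Fix a large $\nu$, and let $S\subset V_\theta$ be a disjoint union of $\theta$-balls. Suppose first that one of the numbers $1/\theta$ and $\theta^{-1/(3\nu)}$ is not degenerate. Then Proposition \ref{prop:primes} applies to it, with $j=1$ or $j=3\nu$ and with arbitrarily small $\kappa$, and gives $(\int_Su)^2\lessapprox\theta|S|$.

If both numbers are degenerate, we use Proposition \ref{prop:small} when $|S|\leq\theta^{8/3}$ and Proposition \ref{prop:large} otherwise. In every case
\[
\Big(\int_Su\Big)^2\lessapprox\theta^{2/3-1/(3\nu)}|S| .
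\]
As $\nu$ is arbitrary, Lemma \ref{lem:weak} gives the first assertion.

For the second, take $P=\lambda^\delta$ and let $j\geq0$ be maximal with $P^j\leq1/\theta$. Then $j\leq1/(2\delta)$ and $P^{-j(1-4\kappa)}\leq P\theta^{1-4\kappa}$. Proposition \ref{prop:primes} and Lemma \ref{lem:weak} complete the proof. \qed

\section{Kakeya--Nikodym norms}

We now prove Theorem \ref{thm:KN}. After a bounded conjugation, we may assume that the axis of $\mathcal T$ lifts to the vertical unit segment centered at $o$. Put
\[
Z_\theta=\{g\in\Omega:|ac|+|bd|\leq\theta\}\subset V_\theta .
\]
Proposition \ref{prop:lift}, \eqref{eq:flow} and \eqref{eq:time} give
\[
\|\psi\|_{L^2(\mathcal T)}^2\ll\eta+\eta\sum_{\substack{\eta\leq\theta\leq1\\ \theta\text{ dyadic}}}\theta^{-1}\int_{Z_\theta}U^2 .
\]
If $g$ is within $\theta$ of $Z_\theta$, both points of $\partial g$ are within $O(\theta)$ of $\{0,\infty\}$. So a disjoint union $S$ of $\theta$-balls centered in $Z_\theta$ has $|S|\ll\theta^4$.

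If $1/\theta$ is degenerate we apply Proposition \ref{prop:small}, and otherwise Proposition \ref{prop:primes} with $j=1$ and small $\kappa$. Either gives $(\int_Su)^2\lessapprox\theta|S|$. By Lemma \ref{lem:weak}, $\int_{Z_\theta}U^2\ll\theta^{1-\epsilon}$. Therefore $\|\psi\|_{L^2(\mathcal T)}^2\ll\lambda^{-1/2+\epsilon}$. \qed

\end{document}
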